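\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\ba}{\bar{\alpha}}
\newcommand{\thin}{\theta^{\mathrm{in}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dH}{\dot{H}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spec}{spec}
\allowdisplaybreaks

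\begin{document}
\title[Spontaneous stochasticity of the SQG equations]{Spontaneous stochasticity of the surface quasi-geostrophic equations: the case of vanishing transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a deterministic, compactly supported, almost Lipschitz initial datum from which the zero-noise limit of the unforced surface quasi-geostrophic equations is random. The noise is Kraichnan transport noise of amplitude $\eps$ and of any regularity $\alpha\in(0,1)$, and the viscosity is at most $\eps^2$. For $\alpha<\frac12$ and zero viscosity, the equation is known to be pathwise well posed for each $\eps>0$. We prove that no limit point of the laws of these solutions as $\eps\to0$ is a Dirac mass. Outside a set of amplitudes of logarithmic density zero, the limit points have no atoms at all. With probability bounded below, two independent realizations separate in an arbitrarily short time by an amount that does not depend on $\eps$. For Lipschitz radial data the limit is deterministic. The proof uses only the weak formulation and the monotonicity of Lebesgue norms, so it is unaffected by possible singularities.
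\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Lorenz \cite{L69} argued that a flow with many scales of motion can have a finite horizon of predictability: an error confined to very small scales reaches the large ones in a time that stays bounded as the error is reduced. The modern form of this conjecture is called Eulerian spontaneous stochasticity. It asserts that solutions with deterministic data remain random when the noise and the viscosity are sent to zero \cite{EB20,BMEG24}. The surface quasi-geostrophic (SQG) equations are a standard setting for it \cite{RS08,PDS14,VTB24}. For these equations the evidence has been numerical; see \cite{MM26} for a review of the subject and of the simplified models in which proofs are available.

The same question arises in the theory of regularization by noise. Yamazaki \cite{Y23} proved by convex integration that linear multiplicative noise does not give uniqueness in law for the SQG equations, in a class where the temperature is only a distribution. Among bounded solutions, on the other hand, rough transport noise does restore uniqueness \cite{GLP26}. One may therefore hope to single out the physical solution of the deterministic equation by letting this noise vanish; see \cite{F11} for this program. We show that the procedure can produce a non-trivial probability law in place of a single solution.

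\subsection{Review of past works}
With $\Lambda\triangleq(-\Delta)^{1/2}$ and $x^\bot\triangleq(-x_2,x_1)$, the SQG equations on $\R^2$ are
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\bot\Lambda^{-1}\theta .
\end{equation}
We study the Stratonovich perturbation
\begin{equation}\label{ssqg}
d\theta+[u\cdot\nabla\theta+\nu\Lambda^\gamma\theta]\,dt+\eps\nabla\theta\cdot\circ\,dW=0,\qquad \gamma\in(0,2],\quad 0\le\nu\le\eps^2 .
\end{equation}
Here $W=\sum_ke_k(x)B_k(t)$ is the Kraichnan noise of regularity $\alpha\in(0,1)$. The $B_k$ are independent Brownian motions. The covariance $\sum_ke_k(x)\otimes e_k(x')$ is a function of $x-x'$ with Fourier transform
\[
c_\alpha(1+|\xi|^2)^{-1-\alpha}\bigl(\mathrm{Id}-\xi\otimes\xi/|\xi|^2\bigr),
\]
normalized so that $\sum_ke_k(x)\otimes e_k(x)=2\,\mathrm{Id}$. The law of $W$ is invariant under rotations.

Resnick \cite{R95} constructed global weak solutions of \eqref{sqg} in $L^2$. Convex integration gives non-uniqueness in weaker classes, starting with \cite{BSV19} and recently reaching $L^{4/3+}$ \cite{BJN26}; stochastic versions include \cite{HZZ23,Y23}. With an external force, Castro, Faraco, Mengual, and Solera \cite{CFMS25} proved non-uniqueness in the supercritical Sobolev spaces by extending the method of Vishik \cite{V18}.

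Uniqueness by rough Kraichnan noise was first proved for the 2D Euler equations \cite{CM23}; see \cite{BG26} for refinements. For \eqref{ssqg} with $\nu=0$, Galeati, Luongo, and Pappalettera \cite{GLP26} proved the following. If $1<p_1\le2<p_2<\infty$ and $\alpha<\frac12-\frac1{p_2}$, then data in $L^{p_1}\cap L^{p_2}$ have a strong solution, pathwise unique in $L^\infty_{\omega,t}(L^{p_1}\cap L^{p_2})$, and it is the limit of the viscous approximations. Zero-noise limits have been analyzed for ordinary differential equations, beginning with \cite{BB82}; see \cite{GGS26} for recent non-selection results.

The closest works concern the deterministic 2D Euler equations. Choi \cite{Ch26}, Coiculescu \cite{Co26}, and Hou, Qin, Song, and Zhang \cite{HQSZ26a,HQSZ26b} recently proved non-uniqueness without force for unbounded vorticity. They use cascades in which each unstable structure triggers a larger one. In the constructions of \cite{Co26,HQSZ26a}, a chosen perturbation is placed at the innermost level of a truncated datum, and the evolution after saturation is supplied by the global theory of the 2D Euler equations. Neither device is available here. The perturbation is random and acts on all levels at once, and there is no such global theory for \eqref{sqg}.

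\section{Statement of main results}
\subsection{Statements of Theorems \ref{T1}--\ref{T2}}
We write $\ip{f,g}\triangleq\int fg\,dx$ and $\cN(\theta,f)\triangleq\int\theta\,\nabla^\bot\Lambda^{-1}\theta\cdot\nabla f\,dx$, and we use polar coordinates $(r,\phi)$. Given $\thin\in L^1\cap L^\infty$, let $\mathfrak B$ be the set of functions whose $L^1$, $L^2$, and $L^\infty$ norms do not exceed those of $\thin$. It is compact and metrizable in the weak topology of $L^2$. Put $\mathcal K\triangleq C([0,\infty);\mathfrak B)$.

\begin{define}\label{Dsol}
A solution of \eqref{ssqg} is an adapted process with paths in $\mathcal K$, on any filtered probability space carrying $W$, such that for all $f\in C_c^\infty$
\begin{equation}\label{weak}
\begin{aligned}
\ip{\theta(t),f}=\ip{\thin,f}&+\int_0^t\bigl[\cN(\theta,f)+\ip{\theta,(\eps^2\Delta-\nu\Lambda^\gamma)f}\bigr]d\tau\\
&+\eps\sum_k\int_0^t\ip{\theta,e_k\cdot\nabla f}\,dB_k .
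\end{aligned}
\end{equation}
Weak solutions of \eqref{sqg} are defined by \eqref{weak} with $\eps=\nu=0$.
\end{define}

The usual regularizations obey the maximum principle, so their limits belong to this class. In particular, so does the unique solution of \cite{GLP26} when $\alpha<\frac12$ and $\nu=0$. By uniqueness, its law is invariant under rotations if $\thin$ is radial.

\begin{theorem}\label{T1}
Let $\alpha\in(0,1)$. There exist
\begin{itemize}
\item a radial, compactly supported, continuous $\thin$, smooth away from the origin, with $|\nabla\thin(x)|\le C|\log|x||^{C}$ near the origin;
\item functions $g_m\in H^\infty(\R^2)$ of the form $g(r)e^{2i\phi}$, numbers $\delta_m>0$, and times $t_m\downarrow0$, for $m\ge m_0$;
\item constants $c>0$, $b>1$, and a sequence $\eps_q$ with $4b^q\le\log(1/\eps_q)\le6b^q$,
\end{itemize}
with the following property. Let $\theta^\eps$ be any solutions of \eqref{ssqg} starting from $\thin$, with any $\nu=\nu(\eps)\in[0,\eps^2]$. For $n\ge m_0$ put
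\[
\mathcal E_n\triangleq\Bigl\{\theta\in\mathcal K:\ \sup_{t\le t_m}|\ip{\theta(t),g_m}|\ge\delta_m\ \text{ for all }m_0\le m\le n\Bigr\}.
\]
Then for every $n$,
\begin{equation}\label{main}
\liminf_{\eps\to0}\mathbf P(\theta^\eps\in\mathcal E_n)\ge c .
\end{equation}
Moreover, $\mathbf P(\theta^\eps\in\mathcal E_n)\to1$ along every sequence $\eps\to0$ such that
\begin{equation}\label{regular}
\min_q|\log(\eps/\eps_q)|\to\infty .
\end{equation}
\end{theorem}

Condition \eqref{regular} holds, for example, outside the set where $\min_q|\log(\eps/\eps_q)|\le|\log\eps|^{1/2}$. This set has logarithmic density zero.

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, the laws of $\theta^\eps$ are tight on $\mathcal K$. Let $\mathbf Q$ be any limit point as $\eps\to0$.
\begin{enumerate}
\item $\mathbf Q$ is concentrated on bounded weak solutions of \eqref{sqg} with datum $\thin$. It gives mass at least $c$ to those that are non-radial on every interval $[0,t]$, $t>0$. This mass is $1$ if the sequence satisfies \eqref{regular}.
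\end{enumerate}
Suppose in addition that the law of each $\theta^\eps$ is invariant under rotations. This is automatic when $\alpha<\frac12$ and $\nu=0$.
\begin{enumerate}[resume]
\item $\mathbf Q$ is not a Dirac mass. If the sequence satisfies \eqref{regular}, then $\mathbf Q$ has no atoms.
\item If $\tilde\theta^\eps$ is an independent copy of $\theta^\eps$, then for every $m\ge m_0$
\[
\liminf_{\eps\to0}\mathbf P\Bigl(\sup_{t\le t_m}|\ip{\theta^\eps(t)-\tilde\theta^\eps(t),g_m}|\ge\delta_m\Bigr)\ge\frac c2 .
\]
\end{enumerate}
\end{theorem}

Part (3) is the finite predictability horizon of Lorenz. It requires the noise. Without noise, $e^{-\nu t\Lambda^\gamma}\thin$ solves the dissipative equation and converges to the steady solution $\thin$ as $\nu\to0$. Along sequences satisfying \eqref{regular}, this steady solution has probability zero in the limit.

\begin{remark}\label{Rsharp}
The regularity of the datum is sharp up to the power of the logarithm. If a radial, compactly supported datum $\Theta$ is Lipschitz, then every solution of \eqref{ssqg} satisfies $\mathbb E\nm{\theta^\eps(t)-\Theta}_{L^2}^2\le Ce^{Ct}\eps^{4/3}$. We prove this in Section \ref{S4}.
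\end{remark}

\begin{remark}
We do not prove that $\mathbf Q$ is independent of the sequence, and we make no claim about generic data. We also do not know whether condition \eqref{regular} can be removed.
\end{remark}

\subsection{New ideas and novelties to overcome the difficulties}
The datum is a sum of concentric copies of an unstable vortex, with sizes $\ell_j\to0$ and growth rates $\lambda_j=\rho^j$. When level $m$ saturates, it excites level $m-1$. Nested rings appear in \cite{Co26}. Taking $\rho$ close to $1$, so that the linear stage dominates the signal passed to the next level, appears in \cite{HQSZ26a}. Unstable SQG vortices with two interfaces were constructed in \cite{CFMS25}; we need finer spectral information and build our own. Three further ideas are needed.

\emph{Saturated levels.} Once a level saturates, nothing is known about it, and even its support is uncontrolled. Its effect on the next unstable mode is bounded by its $\dH^{-1/2}$ energy. We bound this energy at the correct scale, with an arbitrarily small exponential rate, using only the $L^2$ inequality and duality. The constant does not depend on $\rho$, while the signal carries a factor $(\rho-1)^{-1}$. The signal therefore dominates for every weak solution.

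\emph{Starting the cascade.} The noise destroys the smallest levels, and their remains might cancel the random input of their neighbors. We group the levels into clusters separated by very large gaps. For every $\eps$ there is then a level where the noise is weak enough to be treated linearly, yet stronger than the influence of all smaller levels. The steps inside a cluster raise $\lambda_j$ enough for the next gap to be crossed quickly.

\emph{Competition between the cascade and the noise.} At exactly one level, the incoming signal and the amplified noise can have the same size. We determine their ratio up to a bounded factor and use the non-degeneracy of two Gaussian variables. This is the origin of the sequence $\eps_q$.

Section \ref{Section3} collects preliminaries. Section \ref{S4} deduces Theorem \ref{T2} from Theorem \ref{T1}, which is proved in Section \ref{S5}. The two deterministic linear results are proved in the Appendix.

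\section{Preliminaries}\label{Section3}
We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Put $\cX\triangleq\dH^{1/2}\cap\dH^2$. Note that $\mathfrak B$ is bounded in $\dH^{-1/2}\cap L^2$.

\begin{lemma}\label{LN}
$|\cN(w,f)|\lesssim\nm{w}_{\dH^{-1/2}}^2\nm{\nabla^2f}_{L^\infty}$ and $|\cN(w,f)|\lesssim\nm{w}_{L^2}^2\nm{f}_{\dH^2}$.
\end{lemma}
\begin{proof}
Let $\psi=\Lambda^{-1}w$ and $v=\nabla^\bot f$, so that $\cN(w,f)=-\ip{\Lambda\psi,v\cdot\nabla\psi}$. Write this with the Gagliardo form of $\Lambda$ and integrate by parts in both variables, using $\nabla\cdot v=0$. This gives
\[
|\cN(w,f)|\lesssim\iint\frac{|\psi(x+h)-\psi(x)|^2\,|v(x+h)-v(x)|}{|h|^4}\,dx\,dh .
\]
The first bound follows at once. H\"older's inequality in $x$ bounds the integral by $C\nm{\nabla v}_{L^2}\nm{\psi}_{\dot B^{1/2}_{4,2}}^2$, and $\dH^1\subset\dot B^{1/2}_{4,2}$.
\end{proof}

By density, \eqref{weak} holds for all $f\in\cX$. Solutions are strongly continuous in $\dH^{-1/2}$. Indeed, very low and very high frequencies are uniformly small, and each frequency band is continuous in $L^2$ by \eqref{weak}.

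We call the functions $f(r)e^{in\phi}$ \emph{sector $n$}. There $\Lambda^{-1}$ acts by $f\mapsto\int K_n(r,r')f(r')r'dr'$, with the symmetric kernel
\[
K_n(r,r')\triangleq\frac1{2\pi}\int_0^{2\pi}\frac{\cos n\phi}{|r-r'e^{i\phi}|}\,d\phi .
\]
For $n\ge1$ and $r\le r'/2$, the binomial series gives
\begin{equation}\label{kern}
0\le K_n\le\frac{2r^n}{r'^{n+1}},\qquad K_1=\frac{r}{2r'^2}\Bigl(1+O\bigl(\tfrac{r^2}{r'^2}\bigr)\Bigr),\qquad K_2=\frac{3r^2}{8r'^3}\Bigl(1+O\bigl(\tfrac{r^2}{r'^2}\bigr)\Bigr).
\end{equation}
Let $\Theta\in C_c^\infty$ be radial and put $D\triangleq\Theta'/r$. The velocity of $\Theta$ is $\Omega x^\bot$, where
\[
\Omega(r)=\Omega_\Theta(r)\triangleq r^{-1}\int K_1(r,r')r'\Theta'(r')\,dr' .
\]
The function $\Omega$ is smooth on $\R^2$, and $|\nabla^k\Omega|\lesssim r^{-3-k}$ at infinity. We have
\begin{equation}\label{lin}
\cN(\Theta+w,f)=\ip{w,\cL f}+\cN(w,f),\qquad \cL f\triangleq\Omega\,\partial_\phi f-\Lambda^{-1}(D\,\partial_\phi f).
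\end{equation}
On sector $n$, $\cL$ equals $inH_n$, where
\[
H_nf\triangleq\Omega f-\int K_n(\cdot,r')f(r')\Theta'(r')\,dr' .
\]
Thus the restriction of $\cL f$ to $\operatorname{supp}D$ depends only on the restriction of $f$. On $L^2(|\Theta'|dr)$, the operator $H_n$ is a real multiplication plus a compact operator. It is self-adjoint if $\Theta$ is monotone.

\section{Proof of Theorem \ref{T2}}\label{S4}
Fix $f\in C_c^\infty$. By \eqref{weak}, $\ip{\theta^\eps,f}$ is the sum of a uniformly Lipschitz process and a martingale whose quadratic variation is $O(\eps^2t)$. Hence the laws are tight on $\mathcal K$.

After symmetrization, $\cN(\theta,f)$ is a quadratic form with kernel a multiple of
\[
(x-y)^\bot\cdot(\nabla f(x)-\nabla f(y))\,|x-y|^{-3}.
\]
The part with $|x-y|<h$ has norm $O(h)$ on $L^2$, and the rest is Hilbert--Schmidt. So $\cN(\cdot,f)$ is continuous on $\mathfrak B$, and $\mathbf Q$ is concentrated on weak solutions of \eqref{sqg}.

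The sets $\mathcal E_n$ are closed and decreasing. By Theorem \ref{T1} and the portmanteau theorem, $\mathbf Q(\bigcap_n\mathcal E_n)\ge c$, and this mass is $1$ under \eqref{regular}. Radial functions are orthogonal to $g_m$, and $t_m\to0$. This proves (1).

Rotation invariance passes to $\mathbf Q$. A non-radial path has infinitely many distinct rotations, so it cannot be an atom. This proves (2).

A rotation by $\pi/2$ preserves the law of $\tilde\theta^\eps$ and changes the sign of $\ip{\tilde\theta^\eps,g_m}$. Since $\max\{|a-\tilde a|,|a+\tilde a|\}\ge|a|$, part (3) follows from \eqref{main}. \qed

\begin{proof}[Proof of Remark \ref{Rsharp}]
Let $\Theta_h$ be a radial mollification of $\Theta$ at scale $h$. Put
\[
\Xi\triangleq\nm\Theta_{L^2}^2-2\ip{\theta^\eps,\Theta_h}+\nm{\Theta_h}_{L^2}^2\ \ge\ \nm{\theta^\eps-\Theta_h}_{L^2}^2 .
\]
Test \eqref{weak} with $\Theta_h$ and use \eqref{lin} around $\Theta_h$. The linear term vanishes, and $|\cN(w,\Theta_h)|\le\nm{\nabla\Theta}_{L^\infty}\nm w_{L^2}^2$. Hence $\frac d{dt}\mathbb E\Xi\lesssim\mathbb E\Xi+\eps^2/h$, while $\Xi(0)\lesssim h^2$. Take $h=\eps^{2/3}$.
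\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}
\subsection{Setups}
We fix
\begin{equation}\label{par}
\ba\triangleq1-\alpha,\qquad p\triangleq5-\frac\ba2,\qquad b\triangleq\frac{20}\ba,\qquad\eta\triangleq10^{-7}\ba^2 .
\end{equation}

\begin{proposition}\label{PV}
There is a radial $V\in C_c^\infty$, constant near the origin, such that $\Omega_V(0)=0$ and $V'$ is a finite sum of one-signed smooth functions with disjoint supports. The associated operators $\cA_n\triangleq inH_n$ on $L^2(|V'|dr)$ satisfy the following.
\begin{enumerate}[(a)]
\item $\re(\cA_nf,f)\le\eta\nm f^2$ for all $n\ge3$.
\item $\spec\cA_1\subset\{\re z<\eta\}$ and $\spec\cA_2\subset\{z_0\}\cup\{\re z<\eta\}$, where $z_0$ is an algebraically simple eigenvalue with $\re z_0=1$.
\item The eigenfunction $g_0$ of $z_0$ satisfies $\int r^2g_0V'dr\ne0$ and $\int r^{-3}g_0V'dr\ne0$.
\end{enumerate}
\end{proposition}

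Let $\rho\in(1,2)$, to be fixed close to $1$. The set $\spec\cA_2\cap\{\re z>0\}$ is countable, so we may require that $\rho^{-i}z_0\notin\spec\cA_2$ for all $i\ge1$. Choose $J\in\mathbb N$ with $R\triangleq\rho^J\in[1/\eta,2/\eta]$, and put
\[
G\triangleq(\rho-1)^{-1},\qquad\zeta\triangleq1-\rho^{-1/2}.
\]
For $q\ge q_0$, the $q$-th \emph{cluster} is $\cC_q\triangleq\{qJ+1,\dots,(q+1)J\}$. For $j=qJ+i\in\cC_q$ define
\begin{equation}\label{levels}
\ell_j\triangleq\exp(-b^q-ib^{q/2}),\qquad\lambda_j\triangleq\rho^j,\qquad\Theta_j(x)\triangleq\lambda_j\ell_jV(x/\ell_j),\qquad Q_j\triangleq\lambda_j\ell_j^5 .
\end{equation}
We take $q_0$ so large that $\sum_j\lambda_j\ell_j\le1$ and the supports of the $\nabla\Theta_j$ are well separated. We then set
\[
\thin\triangleq\sum_j\Theta_j,\qquad t_m\triangleq6\sum_{j\ge m}\lambda_j^{-1}\log(\ell_j/\ell_{j+1}).
\]
Since $\lambda_j\le R\,|\log\ell_j|^{\log R/\log b}$, the datum has the regularity claimed. Since $R>b$, we have $t_m\downarrow0$.

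From now on, the constants in $\lesssim$ and $\approx$ depend only on $\alpha$ and $V$. A subscript $\rho$ allows dependence on $\rho$ as well. The symbol $o(1)$ refers to $m\to\infty$ with $\rho$ fixed, and is uniform in $\eps$, $\nu$, and the solution.

Let $\Theta^m\triangleq\sum_{j\le m}\Theta_j$, and let $\cL_m$ be the operator \eqref{lin} for $\Theta^m$. By the \emph{units of level $m$} we mean the rescaling of \eqref{sqg} in which $\ell_m=\lambda_m=1$.

\begin{proposition}\label{PL}
For large $m$ and $0\le m-j<2J$, the operator $\cL_m$ has an eigenfunction $g_j^m\in H^\infty$ in sector $2$, with eigenvalue $z_j^m=\lambda_j(z_0+o(1))$. Put $x_j^m\triangleq\re z_j^m$. The following hold.
\begin{enumerate}[(a)]
\item $\nm{g_j^m}_{\dH^\beta}\lesssim_\rho\ell_j^{3-\beta}$ for $\frac12\le\beta\le2$, and $\nm{\nabla^2g_j^m}_{L^\infty}\lesssim_\rho1$. Moreover, $\nm{\nabla^2g_m^m}_{L^\infty}\lesssim1$ and $\nm{\nabla^2g_{m-1}^m}_{L^\infty}\lesssim G$.
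\item For $j<m$ we have $g_j^{m-1}=(1+o(1))g_j^m+d_j$, with a scalar factor $1+o(1)$ and $\nm{d_j}_{\dH^{1/2}}\lesssim_\rho\ell_m^{5/2}$. Moreover, $d_{m-1}=G'g_m^m+d'$ with $|G'|\approx G$ and $\nm{d'}_{\dH^{1/2}}\lesssim\ell_m^{5/2}$.
\item There is a projection on real functions, commuting with $\cL_m$, of the form
\[
\Pi f=2\re\sum_{m-J<j\le m}c_j(f)g_j^m,\qquad|c_j(f)|\lesssim\ell_j^{-5/2}\nm f_{\dH^{1/2}} .
\]
In the units of level $m$, the operator $S(t)\triangleq e^{t\cL_m}(1-\Pi)$ has norm $\lesssim e^{3\eta t}$ on $\dH^{1/2}$ and on $\cX$, for all $t\ge0$.
\item $\sum_k|\ip{\Theta^m,e_k\cdot\nabla g_j^m}|^2\approx\lambda_j^2\ell_j^{2(5-\ba)}$.
\end{enumerate}
\end{proposition}

Now let $\theta$ be a solution of \eqref{ssqg} with $\eps$ small. Define $q$ and the levels $m_1,m_2$ by
\begin{equation}\label{choice}
\ell_{(q+2)J}^p<\eps\le\ell_{(q+1)J}^p,\qquad m_1\triangleq(q+1)J,\qquad m_2\triangleq qJ .
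\end{equation}
We consider only levels $m\le m_1$, for which $\eps\le\ell_m^{9/2}$. Put
\[
L\triangleq\log(1/\eps),\qquad\eps'\triangleq\eps^{1-30\eta},\qquad\eps''\triangleq\eps^{1-50\eta},\qquad\sigma_j\triangleq\eps\lambda_j^{1/2}\ell_j^{5-\ba}.
\]
Note that $\lambda_{m_1}$ is bounded by a power of $L$. Define
\[
w_m\triangleq\theta-\Theta^m,\qquad Y_m\triangleq\nm{w_m}_{\dH^{-1/2}},\qquad X_m^2\triangleq\nm\thin_{L^2}^2-2\ip{\theta,\Theta^m}+\nm{\Theta^m}_{L^2}^2 .
\]
Both $X_m$ and $Y_m$ are continuous in time. The $L^2$ bound in Definition \ref{Dsol} gives $\nm{w_m}_{L^2}\le X_m$. Since $X_{m-1}^2=X_m^2+2\ip{w_m,\Theta_m}+\nm{\Theta_m}_{L^2}^2$, we get
\begin{equation}\label{Xstep}
X_{m-1}\le X_m+\nm{\Theta_m}_{L^2}.
\end{equation}
By \eqref{weak} and \eqref{lin}, for $f\in\cX$,
\begin{equation}\label{weq}
d\ip{w_m,f}=\bigl[\ip{w_m,\cL_mf}+\cN(w_m,f)+\mathcal D(f)\bigr]dt+dM^m(f)+d\tilde M^m(f).
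\end{equation}
Here $\mathcal D(f)\triangleq\ip{\theta,(\eps^2\Delta-\nu\Lambda^\gamma)f}$ satisfies $|\mathcal D(f)|\lesssim\eps^2\nm f_\cX$, and
\[
dM^m(f)\triangleq\eps\sum_k\ip{\Theta^m,e_k\cdot\nabla f}\,dB_k,\qquad d\tilde M^m(f)\triangleq\eps\sum_k\ip{w_m,e_k\cdot\nabla f}\,dB_k .
\]
We remove the Gaussian martingale from the equations of the unstable modes by setting
\[
Z_j^m(t)\triangleq\int_t^\infty e^{z_j^m(t-\tau)}dM^m_\tau(g_j^m),\qquad a_j^m\triangleq\ip{\theta,g_j^m}+Z_j^m .
\]
The process $Z_j^m$ is stationary and Gaussian, with standard deviation $\approx\sigma_j$ by Proposition \ref{PL}(d). It is not adapted, but it is used only pathwise. We have $a_j^m(0)=Z_j^m(0)$ and
\begin{equation}\label{aeq}
da_j^m=\bigl[z_j^ma_j^m+\cN(w_m,g_j^m)+\mathcal D(g_j^m)\bigr]dt+d\tilde M^m(g_j^m).
\end{equation}

\begin{lemma}\label{Lnoise}
With probability tending to $1$ as $\eps\to0$, the following hold for all large $m\le m_1$, all $0\le T\le t\le3L/\lambda_m$, all $X\ge\max\{\eps,\sup_{[T,t]}X_m\}$, and all $f\in\cX$.
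\begin{enumerate}[(a)]
\item $|Z_j^m(t)|\le L\sigma_j$ for $0\le m-j<2J$.
\item $|\tilde M^m_t(f)-\tilde M_T^m(f)|\le\eps'X\nm f_{\dH^1}$.
\item The stochastic convolution $\int_T^t(dM^m_\tau+d\tilde M^m_\tau)(S(t-\tau)f)$ is bounded by
\[
\eps'\nm f_{\dH^{1/2}}+\eps'X\bigl(\nm f_{\dH^1}+\ell_m^{-1/2}\nm f_{\dH^{1/2}}\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
There are $O_\rho(\log L)$ levels. Part (a) follows from Gaussian tail bounds on $O(L)$ intervals of length $1/\lambda_m$.

For the rest we use the following consequence of the factorization method \cite[Chapters 5 and 7]{DZ14}. Let $\mathcal U$ be a strongly continuous semigroup on a Hilbert space, with norm at most $K$ on $[0,\tau]$. Let $\Phi$ be predictable, with Hilbert--Schmidt norm at most $A$. Then the stochastic convolution is continuous, and
\begin{equation}\label{maxi}
\mathbb E\sup_{t\le\tau}\Bigl\lVert\int_0^t\mathcal U(t-\tau')\Phi\,dB_{\tau'}\Bigr\rVert^4\lesssim K^8A^4\tau^2 .
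\end{equation}
The integrand of $M^m$ has Hilbert--Schmidt norm $\lesssim\eps\nm{\Theta^m}_{H^1}\lesssim\eps$ in $\dH^{-1/2}$. For each dyadic $X\in[\eps,C]$, multiply the integrand of $\tilde M^m$ by $1_{\{X_m\le X\}}$. The result has Hilbert--Schmidt norm $\lesssim\eps X$ in $\dH^{-1}$. Almost surely, this truncation does not change the increments on any interval where $X_m\le X$.

For (b), apply \eqref{maxi} with $\mathcal U=\mathrm{Id}$. For (c), take $\mathcal U=S^*$ on the range of $(1-\Pi)^*$. For $M^m$ we work in $\dH^{-1/2}$. For $\tilde M^m$ we work in the dual of $\dH^{1/2}\cap\dH^1$, normed in the units of level $m$. Proposition \ref{PL}(c) and interpolation give $K\lesssim\eps^{-9\eta}$ in both spaces. If $I(t)$ denotes the convolution from $0$, then the convolution from $T$ is $I(t)-\mathcal U(t-T)I(T)$. The total loss is therefore $K^3$ times a power of $L$. Markov's inequality and a union bound finish the proof.
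\end{proof}

Let $I_m$ be the set of levels $j<m$ that lie in the cluster of $m$ or in the preceding one. We now state the inductive hypothesis. The constant $C_1\triangleq2(1+\nm V_{L^2}+\nm V_{\dH^{-1/2}})$ is explicit, and $C_3,\delta$ come from Proposition \ref{PS}. The parameter $y$ is the length scale of the part of the solution that we do not control.

\begin{hypothesis}\label{H}
At level $m\le m_1$, there are a time $T$ and a length $y$, with $s\triangleq y/\ell_m\le1/m$, such that the following hold.
\begin{enumerate}[(a)]
\item $X_m(T)\le C_1\lambda_my^2$ and $Y_m(T)\le C_1\lambda_my^{5/2}$.
\item $A_0\triangleq|a_m^m(T)|/Q_m$ lies in $[C_3s^5,s^4]$. The time $T'$ defined by $A_0e^{x_m^m(T'-T)}=\delta$ satisfies $T'\le3L/\lambda_m$.
\item For $m-J<j<m$,
\[
|a_j^m(T)|\le s^{-\zeta}|a_m^m(T)|+\eps'\ell_j^{5/2}e^{-x_j^m(T'-T)} .
\]
\item $\eps''\le y^{5/2}$, and $\eps''\ell_j^2\le y^3$ for $m-J<j\le m$.
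\end{enumerate}
\end{hypothesis}

\begin{proposition}\label{PS}
There are $C_3,\delta>0$, independent of $\rho$, with the following property. Let $\rho$ be close enough to $1$, and let $m\ge m_0$ with $m_0=m_0(\rho)$ large. On the event of Lemma \ref{Lnoise}, Hypothesis \ref{H} implies the following.
\begin{enumerate}
\item $|\ip{\theta(T'),g_m^m}|\ge\delta Q_m/3$.
\item Hypothesis \ref{H}(a) holds at level $m-1$ and time $T'$, with $y=\ell_m$.
\item For $j\in I_m$,
\[
a_j^{m-1}(T')=(1+o(1))\,e^{z_j^m(T'-T)}a_j^m(T)+\chi_j+O(L\sigma_j),
\]
where $|\chi_j|\lesssim_\rho Q_m$ and $|\chi_{m-1}|\ge4C_3Q_m$.
\item For $j\in I_m$, we have $e^{x_j^m(T'-T)}s^{-\zeta}|a_m^m(T)|=o(Q_m)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1} assuming Proposition \ref{PS}]
We take $g_m\triangleq g_m^m$ and $\delta_m\triangleq\delta Q_m/3$. Write $\ell\triangleq\ell_{m_1}$. In Steps 1--3 below, $o(1)$ may also be read as $\eps\to0$.

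By \eqref{levels}, $\ell_j=\ell^{1+o(1)}$ on $\cC_q$, $\ell_j=\ell^{b+o(1)}$ on $\cC_{q+1}$, and $\ell_j=\ell^{1/b+o(1)}$ on $\cC_{q-1}$. By \eqref{par} and \eqref{choice},
\begin{equation}\label{range}
\ell^{5b-10+o(1)}\le\eps\le\ell^p,\qquad\eps^{-100\eta}\le\ell^{-\ba/100}.
\end{equation}

Let $U$ and $U'$ be $Z_{m_1}^{m_1}(0)$ and $Z_{m_2}^{m_1}(0)$, normalized to have unit variance. The noise is isotropic and the test functions lie in sector $2$, so each of them is a circular complex Gaussian variable. With $x=x_{m_1}^{m_1}$ and $x'=x_{m_2}^{m_1}$, It\^o's isometry bounds their correlations by $2\sqrt{xx'}/(x+x')\le3R^{-1/2}$. Hence the covariance of $(U,U')$ on $\R^4$ is bounded above and below, uniformly in $\eps$.

Fix $K>1$. We work on the event of Lemma \ref{Lnoise}, intersected with $\{K^{-1}\le|U|,|U'|\le K\}$. We apply Proposition \ref{PS} for $m=m_1,m_1-1,\dots,m_0$, with $T=T_{m+1}$ and $T_m\triangleq T'$, starting from $T_{m_1+1}\triangleq0$.

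For $m<m_1$ we always take $y=\ell_{m+1}$. Then Hypothesis \ref{H}(a) follows from conclusion (2) at the previous level. Hypothesis \ref{H}(d) follows from $\eps''\le\ell^3\le y^3$. The lower bound on $A_0$ gives $\lambda_m(T_m-T_{m+1})\le6\log(\ell_m/\ell_{m+1})$. Step 1 will show that
\begin{equation}\label{T1time}
\lambda_{m_1}T_{m_1}=(1+o(1))\log(\ell^{\ba}/\eps)\in[L/2,L].
\end{equation}
Since $L\le6\log(\ell_{m_1}/\ell_{m_1+1})$ and $6\log(1/\ell)\le2L$, it follows that
\[
T_m\le\min\{t_m,\,3L/\lambda_m\}.
\]
So for $m<m_1$ we need only check the bounds on $A_0$ and Hypothesis \ref{H}(c).

\emph{Step 1: the noise starts level $m_1$.} Take $y^5\triangleq\eps\ell^{5-3\ba/4}$. By \eqref{range}, $s\le\ell^{3/4}$ and $y/\ell_{m_1+1}\to\infty$. Since $w_{m_1}(0)=\sum_{j>m_1}\Theta_j$, Hypothesis \ref{H}(a) holds.

Next, $|a_{m_1}^{m_1}(0)|=\eps\ell^{5-\ba+o(1)}=y^5\ell^{-\ba/4+o(1)}$. This gives (b) and \eqref{T1time}. For $j\in\cC_q$, Lemma \ref{Lnoise}(a) gives $|a_j^{m_1}(0)|\le\eps^{-o(1)}|a_{m_1}^{m_1}(0)|$, and (c) follows.

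Finally, \eqref{range} gives $y^5\ge\eps^2\ell^{-\ba/4}\ge(\eps'')^2$. Also $y^5\ge\eps''\ell_j^5$ for $j\in\cC_q$. Hence $y^3=(y^5)^{1/5}(y^{5/2})^{4/5}\ge\eps''\ell_j$, and (d) holds.

\emph{Step 2: the remaining levels of $\cC_q$.} For $j,m\in\cC_q$ we have $L\sigma_j=o(Q_m)$. By conclusions (3) and (4), an induction on $m$ gives, for $m_2<j\le m<m_1$,
\begin{equation}\label{chain}
|a_j^m(T_{m+1})|\lesssim_\rho Q_{m+1},\qquad|a_m^m(T_{m+1})|\ge3C_3Q_{m+1}.
\end{equation}
These bounds imply the bounds on $A_0$, and Hypothesis \ref{H}(c) for $j\in\cC_q$. They also give
\begin{equation}\label{timing}
x_m^m(T_m-T_{m+1})=\log(Q_m/Q_{m+1})+O_\rho(1).
\end{equation}
The right side is $O_\rho(b^{q/2})=o(L)$, so $T_m=(1+o(1))T_{m_1}$ throughout $\cC_q$.

For $j\in\cC_{q-1}$ we keep the contribution of the noise separate. Put $n_j^{m_1}\triangleq Z_j^{m_1}(0)$. In the same induction, conclusions (3) and (4) give, for $m_2\le m<m_1$,
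\[
a_j^m(T_{m+1})=n_j^m+\chi_j^m,\qquad|\chi_j^m|\lesssim_\rho Q_{m+1},
\]
where
\[
n_j^{m}=(1+o(1))\,e^{z_j^{m+1}(T_{m+1}-T_{m+2})}\,n_j^{m+1}+O(L\sigma_j).
\]
Moreover, $|\chi_{m_2}^{m_2}|\ge3C_3Q_{m_2+1}$. The recursion yields
\begin{equation}\label{nup}
|n_j^m|\le\eps^{-o(1)}\sigma_je^{\lambda_jT_{m+1}}\le\eps^{1-2\eta}\ell_j^{5-\ba},
\end{equation}
where we used $\lambda_j\le\eta\lambda_{m_1}$ and \eqref{T1time}. This gives Hypothesis \ref{H}(c) for $j\in\cC_{q-1}$ as long as $m>m_2$.

\emph{Step 3: the competition at level $m_2$.} Write $n\triangleq n_{m_2}^{m_2}$ and $\chi\triangleq\chi_{m_2}^{m_2}$. By \eqref{T1time}, $e^{\lambda_{m_2}T_{m_1}}\ge\eps^{-1/(2R)}$. So the errors $O(L\sigma_{m_2})$ are negligible, and
\begin{equation}\label{nexact}
|n|=(1+o(1))\,|Z_{m_2}^{m_1}(0)|\exp\sum_{m\in\cC_q}x_{m_2}^m(T_m-T_{m+1}).
\end{equation}
Insert \eqref{timing} and $xT_{m_1}=\log(\delta Q_{m_1}/|Z_{m_1}^{m_1}(0)|)$. For fixed $q$, the standard deviations of $Z_j^{m_1}$ are exactly proportional to $\eps$. Also $|\chi|\approx_\rho Q_{m_2+1}$. With $\vartheta\triangleq x'/x=R^{-1}+o(1)$, we obtain
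\begin{equation}\label{ratio}
\frac{|n|}{|\chi|}\approx_\rho|U'|\,|U|^{-\vartheta}\Bigl(\frac\eps{\eps_q}\Bigr)^{1-\vartheta}
\end{equation}
for a deterministic number $\eps_q$ that does not depend on $\eps$, $\nu$, or $K$. Comparing powers of $\ell$ gives
\[
(1-\vartheta)\log(1/\eps_q)=\Bigl(5-\frac{5-\ba}b-\frac\ba R+o(1)\Bigr)b^q .
\]
Thus $4b^q\le\log(1/\eps_q)\le6b^q$ for large $q$.

Suppose that
\begin{equation}\label{nocancel}
|n|/|\chi|\notin[\tfrac12,2].
\end{equation}
Then $|a_{m_2}^{m_2}(T_{m_2+1})|\ge\frac12\max\{|n|,|\chi|\}$, which gives the lower bound on $A_0$. For the upper bound, note that $|n|\le\eps^{1-2\eta}\le\ell^{4.4}$, whereas $Q_{m_2}s^4=\ell^{4+1/b+o(1)}$.

For $j\in\cC_{q-1}$ with $j<m_2$, \eqref{nup} and \eqref{nexact} give
\[
|n_j^{m_2}|/|n|\le\eps^{-o(1)}e^{-(\lambda_{m_2}-\lambda_j)T_{m_2+1}}.
\]
This tends to $0$ by \eqref{T1time}. Hence Hypothesis \ref{H}(c) holds, even without its second term.

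\emph{Step 4: the levels $m\le m_2$.} Here $L\sigma_j\le\eps^{1-\eta}=o(Q_m)$ for all $j$, so the noise no longer matters.

Suppose that $m$ is the last index of its cluster. Then $y=\ell_m^{b+o(1)}$, and the modes $j$ of the preceding cluster enter $I_m$ for the first time. They do not occur in Hypothesis \ref{H}(c). Proposition \ref{PL}(a) gives $|a_j^m(T)|\lesssim_\rho Y_m(T)+L\sigma_j\lesssim\lambda_my^{5/2}$. Since $\lambda_j\le\eta\lambda_m$, we also have $e^{x_j^m(T'-T)}\le y^{-6\eta}$. The product of these two bounds is $o(Q_m)$.

For all other $j\in I_m$, conclusion (4) applies. In every case the first term in conclusion (3) is $o(Q_m)$. So \eqref{chain} holds at level $m-1$ for all $j\in I_m$, and the induction continues down to $m_0$.

By conclusion (1), $\theta\in\mathcal E_{m_1}$ whenever \eqref{nocancel} holds on our event. Note that $m_1\to\infty$ as $\eps\to0$.

\emph{Step 5: probabilities.} Assume \eqref{regular}. For each fixed $K$ and small $\eps$, \eqref{ratio} then implies \eqref{nocancel}. Letting $K\to\infty$ shows that $\mathbf P(\theta^\eps\in\mathcal E_{n'})\to1$ for every $n'$.

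In general, restrict to $|U|\in[1,2]$. Then the ratio in \eqref{ratio} lies between $C^{-1}|U'|\kappa$ and $C|U'|\kappa$, where $\kappa\triangleq(\eps/\eps_q)^{1-\vartheta}$ and $C=C(\rho)\ge1$. If $\kappa\le1/(5C)$, then \eqref{nocancel} holds when $|U'|\in[1,2]$. Otherwise it holds when $|U'|\in[11C^2,12C^2]$. Both events have probability bounded below. Taking $K=12C^2$ proves \eqref{main}.
\end{proof}

\subsection{Proof of Proposition \ref{PS}}
We use the units of level $m$, measure time from $T$, and drop the index $m$ where possible. Thus $X$, $Y$, and $a_j$ are divided by $\lambda_m\ell_m^2$, $\lambda_m\ell_m^{5/2}$, and $Q_m$, respectively. The terms that contain $\eps$ are estimated in the original units, as indicated.

Let $x\triangleq x_m^m=1+o(1)$, and let $t'\le6\log(1/s)$ correspond to $T'$. On $[0,t']$ define
\[
A(t)\triangleq A_0e^{xt}\le\delta,\qquad\bar X\triangleq2C_1s^2+C_2^2A,\qquad\bar Y\triangleq s^{5/2}e^{3\eta t}+A .
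\]
We choose $C_2\ge2C_1$ large, then $\delta$ small and $C_3$ large, then $\rho$, and finally $m_0$. In particular $\bar X\le1$. We claim that
\begin{equation}\label{boot}
X\le\bar X,\qquad Y\le C_2\bar Y\qquad\text{on }[0,t'].
\end{equation}
Both inequalities are strict at $t=0$. By continuity, it suffices to assume \eqref{boot} on $[0,t]$ and to prove the strict inequalities at $t$.

\subsubsection{Bounds on $X$}
Test \eqref{weq} with $\Theta^m$. We have $\cL_m\Theta^m=0$, $M^m(\Theta^m)=0$, and $\nm{\nabla^2\Theta^m}_{L^\infty}\lesssim1$.

In the original units, the integral of $\mathcal D(\Theta^m)$ is $O_\rho(\eps^2L)=o(y^4)$. By Lemma \ref{Lnoise}(b), the martingale is at most $C\eps'$ times the current bound for $X_m$. That bound is at least $y^2\gg\eps'$, by Hypothesis \ref{H}(d). So both terms are $o(\bar X^2)$ after rescaling. Lemma \ref{LN} now gives
\[
X^2\le C_1^2s^4+CC_2^2\bigl(s^5e^{6\eta t}+A^2\bigr)+o(\bar X^2).
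\]
Since $s^5e^{6\eta t'}\le s^{5-36\eta}=o(s^4)$, we get $X^2\le\frac12\bar X^2$ for large $C_2$.

\subsubsection{Bounds on the unstable modes}
We solve \eqref{aeq} by variation of constants. By Lemma \ref{LN}, $|\cN(w,g_j)|\lesssim C_2^2\nm{\nabla^2g_j}_{L^\infty}\bar Y^2$. The term $\mathcal D(g_j)$ is $o(s^5)$, because $\eps^2=o(y^5)$.

Let $\tilde M(t)$ be the increment of $\tilde M^m(g_j)$ on $[0,t]$. We write
\[
\int_0^te^{z_j(t-\tau)}d\tilde M=\tilde M(t)+z_j\int_0^te^{z_j(t-\tau)}\tilde M(\tau)\,d\tau .
\]
By Lemma \ref{Lnoise}(b) and Proposition \ref{PL}(a), $|\tilde M|\lesssim_\rho\eps'\ell_j^2\ell_m^{-3}\bar X$, with the lengths in the original units. There are two cases.
\begin{itemize}
\item If $j>m-J$, this is $o(s^3\bar X)=o(\bar Y^2)$ by Hypothesis \ref{H}(d).
\item If $j\le m-J$, then $(1+t')e^{x_jt'}\le\eps^{-4\eta}$. The whole stochastic integral is then $O_\rho(\eps^{1-34\eta}\ell_m^{-3})=o(1)$.
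\end{itemize}

For $j=m$ we obtain
\begin{equation}\label{top}
|a_m(t)-e^{z_mt}a_m(0)|\le CC_2^2\bigl(s^5e^{xt}+A^2\bigr)\le CC_2^2(C_3^{-1}+\delta)A\le A/2 .
\end{equation}
For $j<m$ we have $x_j\le(1-\zeta)x$. Put $\Psi(t)\triangleq s^{-\zeta}A_0e^{(1-\zeta)xt}$. Since $A_0\le s^4$,
\begin{equation}\label{Psi}
\Psi\le s^{3\zeta}A^{1-\zeta}\le s^3+A .
\end{equation}
The first inequality proves conclusion (4). Using $s^5\le A_0$ and $1+t'\le s^{-\zeta}$, we obtain
\begin{equation}\label{low}
|a_j(t)-e^{z_jt}a_j(0)|\lesssim\bigl(C_2^2\nm{\nabla^2g_j}_{L^\infty}+o(1)\bigr)(\Psi+A^2)+1_{\{j\le m-J\}}\,o(1).
\end{equation}

\subsubsection{Bounds on $Y$}
Put $\mu\triangleq\bar X(t)^{-1/2}\ge1$. The frequencies above $\mu$ contribute at most $\mu^{-1/2}\bar X=\bar X^{5/4}$ to $Y(t)$. For the rest, take a real $f$ with $\nm f_{\dH^{1/2}}=1$ and frequencies at most $\mu$. Then $\nm f_\cX\lesssim\mu^{3/2}$.

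First consider $\Pi f$. By Proposition \ref{PL}(c),
\[
|\ip{w,\Pi f}|\lesssim\sum_{m-J<j\le m}\ell_j^{-5/2}|a_j-Z_j|\lesssim A+o(\bar Y).
\]
For $j=m$ we used \eqref{top}. For $j<m$ we used \eqref{Psi}, \eqref{low}, Hypothesis \ref{H}(c), and the fact that $\ell_j^{-5/2}=o(1)$ in these units. The terms $Z_j$ and the second term in Hypothesis \ref{H}(c) contribute $O_\rho(\eps')=o(y^{5/2})$ in the original units.

Next we apply Duhamel's formula for \eqref{weq} with the test function $S(t-\tau)f$. This is legitimate, because that function is continuous in $\cX$ and continuously differentiable in $\dH^{1/2}$. In the original units, and for $f$ normalized in those units, Lemma \ref{Lnoise}(c) bounds the stochastic terms by
\[
C\eps'\bigl(1+\lambda_m\ell_m^2\bar X(\mu/\ell_m)^{1/2}\bigr)\lesssim\eps'=o(y^{5/2}).
\]
Since $\mu/\ell_m\le1/y$, the term $\mathcal D$ contributes at most $C(\eps')^2y^{-3/2}=o(y^{5/2})$. The second bound of Lemma \ref{LN} therefore gives
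\[
|\ip{w(t),(1-\Pi)f}|\lesssim C_1s^{5/2}e^{3\eta t}+\mu^{3/2}\int_0^te^{3\eta(t-\tau)}\bar X^2d\tau+o(s^{5/2}).
\]
The integral is $\lesssim s^4e^{3\eta t}+C_2^4A^2$, and $\mu^{3/2}=\bar X^{-3/4}\le\min\{s^{-3/2},(C_2^2A)^{-3/4}\}$. Altogether,
\[
Y\lesssim s^{5/2}e^{3\eta t}+A+(C_2^2A)^{5/4}+o(\bar Y)\lesssim\bigl(1+C_2^{5/2}\delta^{1/4}\bigr)\bar Y .
\]
The implicit constant does not depend on $C_2$ or $\rho$. So $Y\le\frac12C_2\bar Y$ for large $C_2$ and small $\delta$, and \eqref{boot} is proved.

\subsubsection{Passing to the next level}
At time $t'$ we have $X\le1$ and $Y\le2C_2\delta\le1$. Conclusion (2) follows from \eqref{Xstep}, $w_{m-1}=w_m+\Theta_m$, and $\rho<2$. Conclusion (1) follows from \eqref{top}, since $Z_m=o(1)$.

Pair the identity in Proposition \ref{PL}(b) with $\theta(t')$. Functions in sector $2$ are orthogonal to $\Theta^m$, so
\[
a_j^{m-1}(t')=(1+o(1))\,a_j^m(t')+\ip{w,d_j}+Z_j^{m-1}-(1+o(1))Z_j^m .
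\]
The last two terms are $O(L\sigma_j)$ in the original units. Together with \eqref{low}, this gives the formula in conclusion (3), with $|\chi_j|\lesssim_\rho1$.

For $j=m-1$ we write $\ip{w,d_j}=G'\ip{\theta,g_m^m}+\ip{w,d'}$. Using $\nm{\nabla^2g_{m-1}^m}_{L^\infty}\lesssim G$ in \eqref{low}, we find
\[
|\chi_{m-1}|\ge c'G\delta-CC_2\delta-CC_2^2G\delta^2-o(1),
\]
where $c',C>0$ do not depend on $\rho$. We fix $\delta$ so small that $CC_2^2\delta\le c'/2$. We then fix $\rho$ so close to $1$ that $c'G\delta/2-CC_2\delta\ge5C_3$. This completes the proof. \qed

\section{Appendix}
\subsection{Proof of Proposition \ref{PV}}
We use standard perturbation theory for bounded operators \cite{K95}.

\emph{Step 1: one front.} Let $F$ be smooth and radial, with $F=1$ for $r\le1-\iota$, $F=0$ for $r\ge1+\iota$, and $F'<0$ in between. Then $d\mu\triangleq-F'dr$ is a probability measure, and the operators $H_n^F$ are self-adjoint on $L^2(\mu)$. For $f=rh$,
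\[
(-H_1^Ff,f)=\frac12\iint K_1(r,r')\,rr'\,|h(r)-h(r')|^2d\mu\,d\mu .
\]
As $\iota\to0$, $K_1\to\infty$ uniformly on the support of $\mu\otimes\mu$. So $0$ is a simple eigenvalue of $H_1^F$, with eigenfunction $r$, and the rest of the spectrum tends to $-\infty$.

The kernel $K_1-K_2$ is continuous at $(1,1)$. Its value there is $\frac1{2\pi}\int_0^{2\pi}\sin\frac{3\phi}2\,d\phi=\frac2{3\pi}$. Hence $H_2^F$ differs by $o(1)$ from $H_1^F$ minus $\frac2{3\pi}$ times the projection onto $r$. By \eqref{kern}, $\omega_0\triangleq-\Omega_F(0)\to\frac12$. We fix $\iota$ so small that
\[
\spec H_1^F\subset\{0\}\cup(-\infty,-10],\qquad\spec H_2^F\subset\{-\omega\}\cup(-\infty,-10].
\]
Here $-\omega$ is a simple eigenvalue, $\omega$ is close to $\frac2{3\pi}$, and the normalized eigenfunction $e$ is close to $1$ in $L^2(\mu)$. We may assume that $\omega_0$ is close to $\frac12$, that $\omega_0/\omega-1\in(1,2)$, and that $\int r^2e\,d\mu$ and $\int r^{-3}e\,d\mu$ are non-zero.

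\emph{Step 2: two fronts in resonance.} For $\kappa\in[1,2]$ and large $\varrho$, let
\[
V(x)=-F(x)+\kappa\varrho^{-1}F(\varrho x).
\]
We identify $L^2(|V'|dr)$ unitarily with two copies of $L^2(\mu)$. The diagonal blocks of $H_n$ are self-adjoint. The inner block is $\omega_0+\kappa H_n^F+O(\varrho^{-2})$, and the outer block is $-H_n^F+O(\varrho^{-3})$. Since $V'$ has opposite signs on the two fronts, the off-diagonal blocks are $-\mathcal B_n$ and $\mathcal B_n^*$. By \eqref{kern}, $\nm{\mathcal B_n}\lesssim\varrho^{-1/2}(2/\varrho)^n$.

For $n\ge3$, it follows that $\re(\cA_nf,f)\lesssim\varrho^{-7/2}\nm f^2$, uniformly in $n$.

By the Schur complement formula, if $c\in\spec H_n$, then the product of the distances from $c$ to the spectra of the two diagonal blocks is at most $\nm{\mathcal B_n}^2$. For $n=1$ these spectra are at distance at least $\frac14$ from each other. Hence $|\im c|\lesssim\varrho^{-3}$.

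For $n=2$, the intermediate value theorem gives a $\kappa$ near $\omega_0/\omega-1$ for which the isolated eigenvalues of the two blocks coincide. Call their common value $\omega'$. The two spectra are otherwise separated. So outside a fixed small disc around $\omega'$, the spectrum of $H_2$ satisfies $|\im c|\lesssim\varrho^{-5}$.

Inside the disc there are exactly two eigenvalues. To first order they are determined by a $2\times2$ matrix with diagonal entries $\omega'$ and off-diagonal entries $\mp\beta$. By \eqref{kern} and the two non-zero moments of $e$, we have $|\beta|\approx\varrho^{-5/2}$. The eigenvalues are therefore $\omega'\pm i\beta+O(\varrho^{-5})$, with eigenvectors $(e,\pm ie)+o(1)$.

Thus $\cA_2$ has a simple eigenvalue $z$ with $\re z\approx\varrho^{-5/2}$, while all the other rates are $O(\varrho^{-3})$. For its eigenfunction $g$, the outer front dominates $M_+\triangleq\int r^2gV'dr$ and the inner front dominates $M_-\triangleq\int r^{-3}gV'dr$. In each case the other front is smaller by a factor $O(\varrho^{-5/2})$. For large $\varrho$, we conclude that $M_\pm\ne0$, and that (a) and (b) hold with $\frac12\eta\re z$ in place of $\eta$.

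\emph{Step 3: removing the rotation at the origin.} Fix this $V$, and add to it a distant front $\kappa\varrho F(x/\varrho)$, with new parameters $\kappa\ne0$ and $\varrho\to\infty$. This changes $\Omega_V(0)$ by exactly $-\kappa\omega_0$.

The new operator $H_n$ is the direct sum of the old $H_n-\kappa\omega_0$ and the self-adjoint $\kappa H_n^F$, up to two errors. One is a real multiplication of size $o(1)$. The other consists of off-diagonal blocks of norm $o(1/n)$, uniformly in $n$. So the rates in (a) and (b) increase by at most $o(1)$, the eigenvalue $z$ persists, and $\re z$ changes by $o(1)$. On the old fronts, the eigenfunction converges to the old one.

On the new front, the eigenvalue equation and \eqref{kern} give
\[
\nm{g(\varrho\,\cdot)}_{L^2(\mu)}\lesssim\varrho^{-3}|M_+|/\re z .
\]
So this front contributes at most $C|\kappa||M_+|/\re z$ to $M_+$, where $C$ depends only on $F$. It contributes $o(1)$ to $M_-$. Both moments remain non-zero if $|\kappa|\le\re z/(2C)$.

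Finitely many such steps, with $\varrho$ large enough at each one, make $\Omega_V(0)=0$. Finally we divide $V$ by $\re z$. \qed

\subsection{Proof of Proposition \ref{PL}}
Except in Step 5, we use the units of level $m$, and we write $\cL,\Omega,D$ for the objects associated with $\Theta^m$. Since $\Omega_V(0)=0$, summing over the levels gives
\begin{equation}\label{coef}
|\nabla^k\Omega|\lesssim_k(1+r)^{-k},\qquad|\nabla^kD|\lesssim_k(1+r)^{-1-k}.
\end{equation}

Let $\Pi_0$ be the spectral projection of $\cA_2$ for $z_0$. The operator $H_2$ is symmetric for the bilinear form $\int fhV'dr$. So $\Pi_0f$ is a non-zero constant times $(\int fg_0V'dr)g_0$. By Proposition \ref{PV}(c), $\Pi_0r^2=\kappa_*g_0$ with $\kappa_*\ne0$.

The eigenvalue equation extends $g_0$ to all $r>0$. By \eqref{kern}, the coefficient of $r^2$ at the origin is $-\frac{3i}{4z_0}\int r^{-3}g_0V'dr\ne0$. We normalize $g_0$ so that this coefficient is $1$.

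\emph{Step 1: decoupling of the levels.} On $\operatorname{supp}D$ we use the components $f_i\triangleq f(\ell_i\cdot)$ and the norms
\[
|f|_\beta^2\triangleq\sum_{i\le m}\ell_i^{-2\beta}\iint|f_i|^2|V'|\,dr\,d\phi .
\]
Let $\kappa_{ij}\triangleq\min\{\ell_i/\ell_j,\ell_j/\ell_i\}$. On sector $n\ge1$, $\cL$ is a matrix of operators. Its $i$-th diagonal entry is $\lambda_i\cA_n$ plus an imaginary multiplication of size $\lesssim n\sum_{j\ne i}\lambda_j\kappa_{ij}^2$. By \eqref{kern}, its $(i,j)$ entry has norm
\[
\lesssim\lambda_j\,nC^n\kappa_{ij}^{\min\{n-\beta,\,n+1+\beta\}}
\]
with respect to $|\cdot|_\beta$. The ratios of consecutive lengths tend to zero, and $\lambda_j=\rho^{j-m}$. Schur's test therefore gives two facts.
\begin{itemize}
\item For $n\ge3$ and $\beta\in\{-\frac12,1\}$, we have $\re(\cL f,f)_\beta\le2\eta|f|_\beta^2$.
\item For $(n,\beta)\in\{(1,-\frac12),(2,-\frac12),(2,2-p)\}$, we have $\cL=\bigoplus_i\lambda_i\cA_n+o(1)$ in operator norm.
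\end{itemize}

For $m-j<2J$, the choice of $\rho$ makes $\lambda_jz_0$ a simple, isolated eigenvalue of the direct sum in sector $2$. The reduced resolvent near it is bounded uniformly in $m$. We obtain eigenvalues $z_j^m$, spectral projections $\Pi_j$, and eigenvectors $g_j^m$. If $g_0^{(j)}$ denotes the vector whose only non-zero component is $g_0$ in position $j$, then
\begin{equation}\label{evec}
|g_j^m-\ell_j^2g_0^{(j)}|_\beta=o(\ell_j^{2-\beta}),\qquad\beta\in\{-\tfrac12,2-p\}.
\end{equation}

Let $\Pi$ be $\sum_{m-J<j\le m}\Pi_j$ on sector $2$, its conjugate on sector $-2$, and zero on the other sectors. After removing these modes, the direct sums in sectors $1$ and $2$ generate semigroups of norm $\lesssim e^{\eta t}$. Indeed, the levels $i\le m-J$ have $\lambda_i\le\eta$. The constant is that of a single vortex, so it does not depend on $\rho$. A perturbation of size $o(1)$ changes this bound to $Ce^{2\eta t}$. Sector $0$ is trivial, and the negative sectors follow by conjugation.

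\emph{Step 2: from $\operatorname{supp}D$ to the plane.} Interpolating $\nm{r^{-1}\partial_\phi f}_{L^2}\le\nm{\nabla f}_{L^2}$ with the identity gives $\nm{r^{-1/2}|\partial_\phi|^{1/2}f}_{L^2}\le\nm f_{\dH^{1/2}}$. This inequality and its dual yield
\begin{equation}\label{hardy}
\bigl||\partial_\phi|^{1/2}f\bigr|_{-1/2}\lesssim\nm f_{\dH^{1/2}},\qquad\nm{\Lambda^{-1}(D\partial_\phi f)}_{\dH^{1/2}}\lesssim\bigl||\partial_\phi|^{1/2}f\bigr|_{-1/2}.
\end{equation}
Applying the first-order inequality to $\nabla f$ gives $|\partial_\phi^2f|_1\lesssim\nm f_{\dH^2}$ on the sectors $|n|\ge3$.

Let $\mathcal R_tf(r,\phi)\triangleq f(r,\phi+t\Omega(r))$. By \eqref{coef}, $\mathcal R_t$ has norm $\lesssim1+|t|$ on $\dH^{1/2}$. It has norm $\lesssim(1+|t|)^k$ on $\dH^{1/2}\cap\dH^k$ for $1\le k\le4$. The nonlocal part of $\cL$ is bounded on $\dH^{1/2}$ and on $\cX$, so $\cL$ generates a group on both spaces.

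Put $\cY\triangleq\dH^{1/2}\cap\dH^4$, which embeds in $C^{2,1/2}$. Suppose that $(\cL-z)f=h$ in sector $2$, with $\re z\ge R^{-2}/2$. Then
\begin{equation}\label{ext}
f=-\int_0^\infty e^{-zt}\mathcal R_t\bigl(h+\Lambda^{-1}(D\partial_\phi f)\bigr)dt .
\end{equation}
By \eqref{hardy}, this bounds $f$ in $\dH^{1/2}$. Then $Df\in L^2$ by Hardy's inequality. Each further use of \eqref{ext} and \eqref{coef} gains one derivative. Hence
\begin{equation}\label{reg}
\nm f_\cY\lesssim|f|_{-1/2}+\nm h_\cY .
\end{equation}
With $h=0$, formula \eqref{ext} extends $g_j^m$ to a smooth eigenfunction on $\R^2$. It decays like $r^{-3}$ and lies in $H^\infty$.

\emph{Step 3: proof of (a) and (b).} By \eqref{evec} and \eqref{reg}, $\nm{g_m^m}_\cY\lesssim1$. By \eqref{kern} and \eqref{evec}, its coefficient of $r^2e^{2i\phi}$ at the origin is $1+o(1)$.

For fixed $j$, we show by induction on $m>j$ that $\nm{d_j}_\cY\lesssim_\rho1$ in the units of level $m$. It follows that $g_j^m$ is a sum of functions $\ell_i^2F_i(x/\ell_i)$, $j\le i\le m$, with $\nm{F_i}_\cY\lesssim_\rho1$. This gives the bounds in (a) that depend on $\rho$.

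Let $f\triangleq g_j^{m-1}$, $z\triangleq z_j^{m-1}$, and $h\triangleq(\cL_m-\cL_{m-1})f$, so that $(\cL-z)f=h$. By induction,
\[
\nm{\nabla^2f}_{L^\infty}+\nm{\nabla^3f}_{H^1}\lesssim_\rho1,\qquad\nm f_\cY\lesssim_\rho\ell_j^{5/2}.
\]
Also $f$ and $\nabla f$ vanish at the origin. The operator $\cL_m-\cL_{m-1}$ is the operator \eqref{lin} for $V$. Hence $|h|\lesssim_\rho(1+r)^{-1}$ and $|\nabla h|\lesssim_\rho(1+r)^{-2}$. Using $\dot W^{1,4/3}\subset\dH^{1/2}$, we get $\nm h_\cY\lesssim_\rho1$.

Put $d_j\triangleq f-\Pi_jf$. Then $(\cL-z)d_j=(1-\Pi_j)h$, so $|d_j|_{-1/2}\lesssim_\rho1$. By \eqref{evec}, $\Pi_jf=(1+o(1))g_j^m$. From $(z_j^m-z)\Pi_jf=\Pi_jh$ we get $|z_j^m-z|\lesssim\ell_j^{-5/2}|h|_{-1/2}$. Finally,
\begin{equation}\label{deq}
(\cL-z_j^m)d_j=h-(z_j^m-z)f .
\end{equation}
So \eqref{reg} gives $\nm{d_j}_\cY\lesssim_\rho1$, which closes the induction.

Now let $j=m-1$. Then the bounds on $f$ and $h$ do not depend on $\rho$. Moreover, $f\to r^2e^{2i\phi}$ locally uniformly. So in the norm $|\cdot|_{-1/2}$, $h$ is within $o(1)$ of the vector whose only non-zero component is $\cA_2r^2$ in position $m$. Hence
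\[
\Pi_mf=\frac{\Pi_mh}{z_m^m-z}=G'g_m^m,\qquad G'=\frac{\kappa_*}{1-\rho^{-1}}+o(1).
\]
The remainder $d'\triangleq d_{m-1}-G'g_m^m$ is within $o(1)$ of the vector with the single component
\[
(\cA_2-z_0/\rho)^{-1}(1-\Pi_0)\cA_2r^2 .
\]
Since $\re z_0/\rho>\frac12$, this gives $|d'|_{-1/2}\lesssim1$.

The equation for $d'$ is \eqref{deq} with the additional source $-(z_m^m-z_{m-1}^m)G'g_m^m$. This source has norm $\lesssim1$ in $\cY$. So $\nm{d'}_\cY\lesssim1$ by \eqref{reg}. This proves (b), and also $\nm{\nabla^2g_{m-1}^m}_{L^\infty}\lesssim G$.

\emph{Step 4: proof of (c).} By Step 1, the normalized eigenvectors are almost orthonormal for $|\cdot|_{-1/2}$. By \eqref{hardy}, $\sum_j\ell_j^5|c_j(f)|^2\lesssim\nm f_{\dH^{1/2}}^2$. Hence
\[
|e^{-t\cL}\Pi f|_{-1/2}\lesssim e^{-t/(2R)}\nm f_{\dH^{1/2}}\qquad\text{for }t\ge0 .
\]
Summing \eqref{ext} over the modes gives
\[
\Pi f=-\int_0^\infty\mathcal R_t\Lambda^{-1}(D\partial_\phi e^{-t\cL}\Pi f)\,dt .
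\]
So $\nm{\Pi f}_{\dH^{1/2}}\lesssim\nm f_{\dH^{1/2}}$. By (a), the modes $j<m$ contribute $o(1)\nm f_{\dH^{1/2}}$ to the $\dH^2$ norm. Therefore $\nm{\Pi f}_\cX\lesssim\nm f_{\dH^{1/2}}$.

Let $\Phi(t)\triangleq S(t)f$. Steps 1 and 2 give
\begin{equation}\label{blk}
\bigl||\partial_\phi|^{1/2}\Phi(t)\bigr|_{-1/2}\lesssim e^{2\eta t}\nm f_{\dH^{1/2}},\qquad|\partial_\phi^2\Phi(t)|_1\lesssim e^{2\eta t}\nm f_\cX .
\end{equation}
For the second bound in the sectors $|n|\le2$, we used $|\cdot|_1\le|\cdot|_{-1/2}$. We also have
\begin{equation}\label{duh}
\Phi(t)=\mathcal R_t\Phi(0)-\int_0^t\mathcal R_{t-\tau}\Lambda^{-1}(D\partial_\phi\Phi)\,d\tau .
\end{equation}
The bound on $\dH^{1/2}$ follows from \eqref{hardy}, \eqref{blk}, and \eqref{duh}.

A smooth, compactly supported, one-signed function $h$ satisfies $|\nabla h|^2\lesssim|h|$. So on level $i$, each of $|\nabla D|^2$, $D^2/r^2$, and $D^4$ is at most $C\ell_i^{-4}|V'(r/\ell_i)|$. Integrating by parts in $r$ and $\phi$ in $\int D^2|\partial_r\partial_\phi\Phi|^2dx$, we obtain
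\[
\nm{\Lambda^{-1}(D\partial_\phi\Phi)}_{\dH^2}^2\approx\nm{\nabla(D\partial_\phi\Phi)}_{L^2}^2\lesssim\nm\Phi_{\dH^2}|\partial_\phi^2\Phi|_1+|\partial_\phi^2\Phi|_1^2 .
\]
Thus, for every $\iota>0$, \eqref{blk} and \eqref{duh} give
\[
\nm{\Phi(t)}_\cX\le C_\iota e^{3\eta t}\nm f_\cX+C\iota\int_0^t(1+t-\tau)^2\nm{\Phi(\tau)}_\cX\,d\tau .
\]
Choose $\iota$ with $C\iota\int_0^\infty(1+\tau)^2e^{-3\eta\tau}d\tau\le\frac12$. The last term can then be absorbed, which proves (c).

\emph{Step 5: proof of (d).} We return to the original units and write $g=g_j^m$. We have $\ip{\Theta^m,e_k\cdot\nabla g}=-\int e_k\cdot g\nabla\Theta^m\,dx$ and $\nabla^\bot\cdot(g\nabla\Theta^m)=-2iDg$. So the sum in (d) is a constant multiple of
\[
\int|\widehat{Dg}(\xi)|^2\,|\xi|^{-2}(1+|\xi|^2)^{-1-\alpha}d\xi .
\]
The Fourier transform of a compactly supported function in sector $2$ vanishes to second order at the origin. Since $\alpha<1$, the part of $Dg$ on level $i$ therefore has $\dH^{-2-\alpha}$ norm $\lesssim\lambda_i\ell_i^{3-\ba}\nm{g_i}$.

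By \eqref{evec} and scaling, the level $i=j$ contributes $\approx\lambda_j\ell_j^{5-\ba}$ to the square root of the integral. For $i>j$, (a) gives $\nm{g_i}\lesssim_\rho\ell_i^2$. For $i<j$, \eqref{evec} with $\beta=2-p$ gives $\nm{g_i}\lesssim\ell_j^p\ell_i^{2-p}$. Such a level contributes $\lesssim\lambda_i\ell_j^{5-\ba}(\ell_j/\ell_i)^{\ba/2}$. So all the levels $i\ne j$ together contribute $o(\lambda_j\ell_j^{5-\ba})$. \qed

\end{document}
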